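\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{note}[theorem]{Remark}
\def\Z{{\mathbb Z}}
\def\E{{\mathbf E}}
\def\Pb{{\mathbf P}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\begin{center}
\textbf{A SINGLE EXPONENTIAL BOUND\\ IN THE COHEN--HOST IDEMPOTENT THEOREM}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
Abstract.
\end{center}

{\it\small
An integer--valued function of Wiener (Fourier--Stieltjes) norm at most $M$ on an arbitrary locally compact group is shown to be a signed sum of $\exp(O(M^4))$ characteristic functions of open cosets. For abelian groups $\exp(O(M^2\log M))$ cosets suffice. We also find the best possible bound for the additive dimension of a set in terms of its size and its Wiener norm. For sets of integers this is the bound conjectured by Bloom and Green.}

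\section{Introduction}

For a locally compact group $G$ denote by $B(G)$ the algebra of functions
$$f(x)=\la\pi(x)v,w\ra\,,$$
where $\pi$ is a continuous unitary representation of $G$. The least possible value of $\|v\|\|w\|$ is denoted by $\|f\|_{B(G)}$, and we call it the Wiener norm of $f$. If $G$ is abelian, then $B(G)$ consists of the transforms
$$\hat\nu(x)=\int_{\hat G}\gamma(x)\,d\nu(\gamma)$$
of complex measures on the dual group, and $\|\hat\nu\|_{B(G)}=\|\nu\|$. In particular, the characteristic function $\chi_A$ of a finite set $A\subset\Z$ has Wiener norm $\int_0^1|\sum_{a\in A}e^{2\pi iat}|\,dt$.

The idempotent theorem, due to P.J.~Cohen \cite{Cohen} for abelian groups and to B.~Host \cite{Host} in general, says that every integer--valued $f\in B(G)$ has the form
$$f=\pm\chi_{x_1H_1}\pm\dots\pm\chi_{x_nH_n}$$
with open subgroups $H_j$. Let $\ell(f)$ be the least possible $n$. How fast can $\ell(f)$ grow with $M=\|f\|_{B(G)}$? Intervals in $\Z$ show that it can be as large as $e^{cM}$, and for abelian groups this is expected to be the truth. B.~Green and T.~Sanders \cite{GS} proved that $\ell(f)\le\exp\exp(O(M^4))$ in the abelian case, and later Sanders \cite{S20} removed one exponential.

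\begin{theorem}
Let $G$ be a finite abelian group, $f:G\to\Z$ and $\|f\|_{B(G)}\le M$. Then $\ell(f)\le\exp(M^{4+o(1)})$.
\end{theorem}

For $G=\mathbb F_2^n$ he obtained the exponent $3+o(1)$, see \cite{S19}. Much less was known without commutativity. For finite groups the bound of \cite{S11} is of tower type, and that of \cite{S21} is triply exponential. We are not aware of any explicit bound valid for all groups.

Our main result shows that the growth is always singly exponential.

\begin{theorem}\label{t:main}
Let $G$ be a locally compact group and $M\ge2$. Let $f\in B(G)$ be integer--valued, $\|f\|_{B(G)}\le M$. Then
\begin{equation}\label{f:general}
\ell(f)\le\exp(CM^4)\,.
\end{equation}
If $G$ is abelian, then
\begin{equation}\label{f:abelian}
\ell(f)\le\exp(CM^2\log M)\,.
\end{equation}
\end{theorem}

Here and below $C,C_0,C_1,\dots$ and the constants in $\ll$ are absolute. We do not reach the expected bound $\exp(O(M))$, which remains open.

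We start from an idea of S.V.~Konyagin and I.D.~Shkredov \cite[\S2]{KS}. By H\"older's inequality, small Wiener norm forces every part of the support to have large energy. This limits the number of independent elements, and the box principle has to be applied to these elements only. A set is called {\it dissociated} if its subset sums are distinct, and $\dim(A)$ is the largest size of a dissociated subset of $A$. In these terms the basic estimate is
\begin{equation}\label{f:old}
\dim(A)\ll M^2\log(2|A|)\,,\qquad M=\|\chi_A\|_{B(G)}\,,
\end{equation}
see also \cite{Pich,Bedert}. Thus a set of $N$ integers with $M\le K\log N$ has dimension $O_K(\log^3N)$. T.F.~Bloom and B.~Green \cite{BG} conjectured that the right bound is $O_K(\log^2N)$. We prove this conjecture.

\begin{theorem}\label{t:dim}
Let $A$ be a finite nonempty subset of a discrete abelian group $G$, and $M=\|\chi_A\|_{B(G)}$. Then
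$$\dim(A)\ll M^2+M\log|A|\,.$$
\end{theorem}

Both terms are needed in general. For $G=\Z$ we have $\log|A|\ll M$ by \cite{Kon,MPS}, and so $\dim(A)\ll M^2$. Bloom and Green also asked for a subset of size $\gg_KN$ and dimension $O_K(\log N)$. That assertion follows from the inverse Littlewood conjecture, a proof of which has been announced in \cite{Als}, and we do not treat it here.

Theorem \ref{t:dim} is proved in \S2. In \S3 we find averages of translates of $f$ which are integer--valued up to an error $e^{-L}$. In any group there are only $O(M^2)$ independent conditions to satisfy, and the box principle costs $\exp(O(M^2L))$. In abelian groups a matrix form of the energy estimate \cite[Lemma 4]{KS} replaces $M^2L$ by roughly $M^2+ML$, which is the same saving as in Theorem \ref{t:dim}. Theorem \ref{t:main} is deduced in \S4. No result of Freiman type is used.

Several other ideas are borrowed. Passing to a function of smaller norm built from translates is the strategy of Host \cite{Host}, and the induction over almost integer--valued functions comes from \cite{GS}. Lemma \ref{l:general} combines the good sets of Malliaris and Shelah \cite{MS} with the margin bound of learning theory. Related averaging and rounding arguments were developed for idempotent Schur multipliers in \cite{GH,BGHJN}. A decomposition of the matrix $f(xy^{-1})$ into contractive idempotents need not be translation invariant, so it does not by itself give cosets.

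\section{Dissociated sets and Wiener norm}

We write real functions on the cube $\{-1,1\}^d$ as $h=\sum_S\hat h(S)x_S$, where $x_S=\prod_{j\in S}x_j$. Norms are taken with respect to the uniform probability measure. For $0<\tau\le1$ Bonami's inequality \cite{Bon} gives
\begin{equation}\label{f:Bonami}
\sum_S\tau^{|S|}\hat h(S)^2\le\|h\|_{1+\tau}^2\le\|h\|_1^2\left(\|h\|_\infty/\|h\|_1\right)^{2\tau}\,.
\end{equation}
It takes the place of Rudin's inequality in \cite{KS}. Its terms with $|S|=1$ lead to (\ref{f:old}), and our gain comes from the terms with $|S|\ge3$.

For $l<j<i$ let $h_{lji}$ be the average of $hx_lx_jx_i$ over $x_l,\dots,x_d$, that is
$$h_{lji}=\sum_{T\subseteq\{1,\dots,l-1\}}\hat h(T\cup\{l,j,i\})\,x_T\,.$$

\begin{lemma}\label{l:triples}
Let $L\ge1$, $0<h\le e^L$ and $\|h\|_1=1$. There is a set $I\subseteq\{1,\dots,d\}$, $|I|\ge3d/4$, such that for every $\rho>0$
$$\sum_{l<j<i,\ \ l,j,i\in I}\left(\|h_{lji}\|_1-\frac{C_0\rho L}{d}\right)_+^2\ll L^2+\frac{L^4}{\rho^2d}\,.$$
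\end{lemma}

{\bf Proof.}
Let $\E$ be the expectation with respect to the measure with density $h$, and let $\E_j$ be the conditional expectation given $x_1,\dots,x_{j-1}$. Then $\|h_{lji}\|_1=\E|\E_l(x_lx_jx_i)|$. Put $b_j=\E_jx_j$ and $V=\sum_jb_j^2$. We have $h=\prod_j(1+b_jx_j)$ and
$$\E_j(1+b_jx_j)^{-1/2}=\tfrac12\left(\sqrt{1+b_j}+\sqrt{1-b_j}\right)\le e^{-b_j^2/8}\,.$$
Hence $\E(h^{-1/2}e^{V/8})\le1$, so that $\E e^{V/8}\le e^{L/2}$. It follows that $\E V\ll L$ and $\E V^2\ll L^2$. Let $I$ be the set of $i$ with
\begin{equation}\label{f:I}
\E\,b_i^2(L+V)\le C_0L^2/d\,.
\end{equation}
If $C_0$ is large, then $|I|\ge3d/4$.

For any function $Z$ the differences $\E_{j+1}Z-\E_jZ$ are orthogonal. Since $\E_j(x_j-b_j)^2\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{f:Bessel}
\sum_j\E\left(\E_j[(x_j-b_j)Z]\right)^2\le\E Z^2\,.
\end{equation}
For $j<i$ put
$$e_{ji}=\E_j[(x_j-b_j)b_i]\,,\qquad c_{ji}=\E_j(x_jx_i)=e_{ji}+\E_j(b_jb_i)\,.$$
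By (\ref{f:Bessel}) we have $\sum_{j<i}\E e_{ji}^2\le\E V\ll L$. Therefore $\sum_{j<i}\E c_{ji}^2\ll L+\E V^2\ll L^2$. Further,
$$\E_l(x_lx_jx_i)=\E_l[(x_l-b_l)c_{ji}]+\E_l(b_le_{ji})+\E_l(b_lb_jb_i)\,.$$
As $|b_i|\le\rho+b_i^2/\rho$, we obtain
$$\|h_{lji}\|_1\le\E\left|\E_l[(x_l-b_l)c_{ji}]\right|+\E|b_le_{ji}|+\rho^{-1}\E|b_lb_j|b_i^2+\rho\,\E|b_lb_j|\,.$$
For $l,j\in I$ the fourth term is at most $C_0\rho L/d$. The squares of the first terms sum to $O(L^2)$ by (\ref{f:Bessel}). The squares of the second terms sum to at most $\E V\cdot\sum\E e_{ji}^2\ll L^2$. Finally, for $i\in I$ Minkowski's inequality and (\ref{f:I}) give
$$\sum_{l,j}\left(\E|b_lb_j|b_i^2\right)^2\le\left(\E Vb_i^2\right)^2\ll L^4/d^2\,,$$
and it remains to sum over $i$.
$\hfill\Box$

\bigskip

{\bf Proof of Theorem \ref{t:dim}.}
Let $\{\lambda_1,\dots,\lambda_d\}\subseteq A$ be dissociated, and put $L=M+\log|A|$. Note that $M\ge1$. We must show that $d\ll ML$, so assume $d\ge8C_0ML$, where $C_0\ge1$. On the cube define
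$$F(x)=\int_{\hat G}\ \sum_{a\in A}\overline{\gamma(a)}\ \prod_{j=1}^d\left(1+x_j\,{\rm Re}\,\gamma(\lambda_j)\right)d\gamma\,.$$
The product is nonnegative and has mean one in $x$. By dissociativity it also has mean one in $\gamma$. Hence $\|F\|_1\le M$ and $\|F\|_\infty\le|A|$. Moreover,
$$\hat F(S)=2^{-|S|}\sum_{\ve\in\{-1,1\}^S}\chi_A\Big(\sum_{j\in S}\ve_j\lambda_j\Big)\,.$$
Thus $F$ is real, $\hat F(\{j\})\ge1/2$, and each $\hat F(S)$ is either zero or at least $2^{-|S|}$.

The functions $F^\pm=M+\max(\pm F,0)$ have means between $M$ and $2M$, and $F=F^+-F^-$. Apply Lemma \ref{l:triples} to $h^\pm=F^\pm/\|F^\pm\|_1\le e^L$, and let $I$ be the intersection of the two resulting sets. Then $|I|\ge d/2$. Put
$$a_{lji}=\|F_{lji}\|_1\le2M\left(\|h^+_{lji}\|_1+\|h^-_{lji}\|_1\right)\,.$$
Fix $k\ge3$ and take $\rho=2^{-k}$. Since $4M\cdot C_0\rho L/d\le2^{-k-1}$, summation over triples in $I$ gives
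\begin{equation}\label{f:heavy}
\sum_{a_{lji}\ge2^{-k}}a_{lji}^2\ll M^2\left(L^2+4^kL^4/d\right)\ll4^kML^3\,.
\end{equation}

Suppose that $|S|=k$, $\hat F(S)\ne0$, and $l<j<i$ are the three largest elements of $S$. Then $a_{lji}\ge\hat F(S)\ge2^{-k}$, and so $\|F_{lji}\|_\infty/a_{lji}\le e^{L+k}$. By (\ref{f:Bonami}) with $\tau=1/L$, the sum of $\hat F(S)^2$ over the sets of size $k$ with this triple is at most $e^{2+2k}L^{k-3}a_{lji}^2$. Together with (\ref{f:heavy}) this yields
$$W_k:=\sum_{S\subseteq I,\,|S|=k}\hat F(S)\le2^k\sum_{S\subseteq I,\,|S|=k}\hat F(S)^2\le M(C_1L)^k\,,\qquad k\ge3\,.$$
On the other hand, $W_1\ge d/4$.

Let $y=\min(d^{-1/2},(2C_1L)^{-1})$. The mean of $F(x)\prod_{j\in I}(1+\sqrt{-1}\,yx_j)$ has modulus at most $M(1+y^2)^{d/2}\le2M$. Its imaginary part is $yW_1-y^3W_3+y^5W_5-\cdots$. Consequently,
$$yd/4\le2M+M\sum_{k\ge3}2^{-k}\le3M\,.$$
So either $d\le144M^2$ or $d\le24C_1ML$.
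$\hfill\Box$

\begin{note}
A dissociated set of $d$ integers has $M\le\sqrt d$, so the term $M^2$ cannot be reduced. The union of $m$ independent $t$--dimensional subspaces of $\mathbb F_2^{mt}$ has $M\le2m$, dimension $mt$ and size at most $m2^t$. So the term $M\log|A|$ cannot be reduced either.
\end{note}

\section{On averages of translates of integer--valued functions}

From now on $M\ge2$, and all measures on $G$ are real and finitely supported. For such a measure $\lambda$ put
$$\lambda g(x)=\sum_y\lambda(y)g(xy)\,,\qquad\pi(\lambda)=\sum_y\lambda(y)\pi(y)\,.$$
Given $g:G\to\Z$, let $H(g)$ be the group of those $y$ for which $g(xy)=g(x)$ for all $x$. Let $s(g)\le\infty$ be the number of left cosets of $H(g)$ on which $g\ne0$.

Suppose that
\begin{equation}\label{f:model}
|g(x)-\la\pi(x)v,w\ra|\le1/10\quad(x\in G)\,,\qquad\|v\|\le M\,,\quad\|w\|=1\,.
\end{equation}
Then $\|\pi(y)v-v\|\ge4/5$ for $y\notin H(g)$, so $H(g)$ is open. Also $|g|\le M+1$. Hence $g$ takes at most $4M$ values, and
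\begin{equation}\label{f:length}
\ell(g)\le2M\,s(g)\,.
\end{equation}
If $s(g)$ is large, then $g$ can be simplified by averaging.

\begin{lemma}\label{l:general}
Assume (\ref{f:model}). Let $0<\eta<1/2$ and $s(g)>(4M/\eta)^{7M^2}$. Then there are a probability measure $\mu$ and an integer--valued function $g'\not\equiv0$ such that
$$\|\mu g-g'\|_\infty\le3M\eta\,,\qquad\|\pi(\mu)v\|^2\le\|v\|^2-1/8\,.$$
\end{lemma}

{\bf Proof.}
Take a finite set $Y$ of more than $(4M/\eta)^{7M^2}$ points of the support of $g$ lying in distinct left cosets of $H(g)$. The vectors $p_y=\pi(y)v$, $y\in Y$, are $4/5$--separated and lie in a ball of radius $M$. Call $Y$ good if for every $x$ the function $y\mapsto g(xy)$ takes one value on at least $(1-\eta)|Y|$ points of $Y$.

Suppose that this fails for some $x$, and that the $p_y$ lie in a ball with centre $z$ and radius $r$. Then two values $n_0<n_1$ are taken on sets $Y_0$, $Y_1$, each of size at least $\eta|Y|/(4M)$. Consider the unit vector $e=\pi(x)^*w$. If ${\rm Re}\la z,e\ra\le n_0+1/2$, then for $y\in Y_1$ we have ${\rm Re}\la p_y-z,e\ra\ge2/5$, whence
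$$\|p_y-z-\tfrac25e\|^2\le r^2-4/25\,.$$
Otherwise the same holds for $Y_0$ with $-e$ in place of $e$. Replace $Y$ by $Y_1$ or $Y_0$ accordingly. This can happen at most $25M^2/4$ times, so we arrive at a good set $Y$ with $|Y|\ge2$.

Let $\mu$ be uniform on $Y$, and let $g'(x)$ be the prevailing value of $g(xy)$. Then $g'$ does not vanish at the identity, and $\|\mu g-g'\|_\infty\le2(M+1)\eta$. Finally,
$$\|v\|^2-\|\pi(\mu)v\|^2=\frac1{2|Y|^2}\sum_{y,y'\in Y}\|p_y-p_{y'}\|^2\ge\frac4{25}\,.$$
$\hfill\Box$

\bigskip

For abelian groups the dependence on the error can be made much better. We need two auxiliary statements. For probability measures on a finite set write $D(\rho\|\omega)=\sum_p\rho(p)\log(\rho(p)/\omega(p))$. For a family of vectors $V_p$ write $V_\rho=\sum_p\rho(p)V_p$.

\begin{lemma}\label{l:energy}
Let $(\Omega,\omega)$ be a finite probability space, $m\ge2$, $0<\delta\le1/10$, and
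$$r=\log(1/\delta)\,,\qquad\Theta=C_2\left(r+m\log(mr)\right)\,.$$
Let $V_p,W_p$, $p\in\Omega$, be vectors of norm at most $\sqrt m$ in a real Hilbert space. Suppose that $K(p,q)=\la V_p,W_q\ra$ is always within $\delta$ of an integer $N(p,q)$, and that the set $\{N\ne0\}$ has $\omega\times\omega$--measure $\alpha\ge\delta^2$. Then there are probability measures $\rho,\rho'$ on $\Omega$ with
$$|\la V_\rho,W_{\rho'}\ra|\ge\frac14\left(1+\frac{D(\rho\|\omega)+D(\rho'\|\omega)}{\Theta}\right)\,.$$
\end{lemma}

The first half of the proof follows \cite[Lemma 4]{KS}, with singular values in place of Fourier coefficients. The second half is a Gaussian decomposition in the spirit of \cite{Lov,Eld}.

\bigskip

{\bf Proof.}
Let $d(p)$ and $d'(q)$ be the measures of the row $p$ and the column $q$ of the set $\{N\ne0\}$. The part of this set where $d(p)<\alpha/4$ or $d'(q)<\alpha/4$ has measure at most $\alpha/2$. Split the rest dyadically, and change the signs of $W$ and $N$ if necessary. We find $a,b\ge\alpha/4$ such that for
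$$S=\{p:a\le d(p)<2a\}\,,\qquad S'=\{q:b\le d'(q)<2b\}$$
the set $E=\{(p,q)\in S\times S':N(p,q)\ge1\}$ has measure $\alpha_1\gg\alpha/r^2$. Note that $\omega(S)\le\alpha/a$ and $\omega(S')\le\alpha/b$.

Regard $\chi_E$ and $K\chi_{S\times S'}$ as kernels of operators on $L^2(\omega)$. Let $t_i$ and $\sigma_i$ be their singular values in decreasing order. The second operator is a product of two operators with Hilbert--Schmidt norms at most $\sqrt{m\omega(S)}$ and $\sqrt{m\omega(S')}$. Therefore
$$\sum\sigma_i\le\frac{m\alpha}{\sqrt{ab}}\,,\qquad\sum\sigma_i^2\le m^2\alpha+\delta^2\le2m^2\alpha\,.$$
Since $K\ge0.9$ on $E$, the trace inequality and H\"older's inequality give
$$(0.9\alpha_1)^4\le\Big(\sum t_i\sigma_i\Big)^4\le\sum t_i^4\cdot\Big(\sum\sigma_i\Big)^2\cdot\sum\sigma_i^2\,.$$
So $\sum t_i^4\gg\alpha ab\,m^{-4}r^{-8}$. But $\sum t_i^4$ is the integral over $(p_0,q_0)\in E$ of the measure of $E\cap R$, where
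$$R=\{p:(p,q_0)\in E\}\times\{q:(p_0,q)\in E\}\,.$$
Each such rectangle has measure at most $4ab$. Hence we can fix one on which $E$ has density $\beta\gg m^{-4}r^{-8}$ and whose measure is $|R|\gg\alpha^2m^{-4}r^{-8}$.

Put $t=3\log(2/\beta)$, and let $\varpi$ be the probability measure proportional to $e^{tK}\chi_R\cdot(\omega\times\omega)$. The mean of $e^{tK}$ over $R$ is at least $\beta e^{0.9t}$, and its logarithm is convex in $t$. It follows that
$$\int K\,d\varpi\ge0.9-t^{-1}\log(1/\beta)\ge1/2\,.$$
Also $D(\varpi\|\omega\times\omega)\le2tm+\log(1/|R|)$.

We may assume that the Hilbert space has finite dimension. Let $(p,q)$ have law $\varpi$, and put $\xi=\sqrt t\,(V_p+W_q)+\zeta$, where $\zeta$ is an independent standard Gaussian vector. In the conditional law of $(p,q)$ given $\xi$, the factor $e^{tK}$ cancels the cross term of $e^{-t\|V_p+W_q\|^2/2}$. So this law is a product $\rho_\xi\times\rho'_\xi$, and
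$$\E\la V_{\rho_\xi},W_{\rho'_\xi}\ra=\int K\,d\varpi\ge1/2\,.$$
The mutual information between $\xi$ and $(p,q)$ is at most $\frac t2\E\|V_p+W_q\|^2\le2tm$. By the chain rule,
$$\E\left(D(\rho_\xi\|\omega)+D(\rho'_\xi\|\omega)\right)\le4tm+\log(1/|R|)\le\Theta$$
if $C_2$ is large. The last two displays show that some value of $\xi$ gives the required pair.
$\hfill\Box$

\bigskip

In the rest of the section $G$ is abelian and is written additively. A product of measures on $G$ means their convolution, $\tilde\lambda(x)=\lambda(-x)$, and $\hat\lambda(\gamma)=\sum_x\lambda(x)\gamma(x)$. Thus $\lambda\hat\nu$ is the transform of the measure $\hat\lambda\nu$. The use of Chebyshev polynomials in the next lemma goes back to \cite{Mela}, see also \cite{S20}.

\begin{lemma}\label{l:sequence}
Let $m\ge2$, $J=\lceil20m^2\rceil$ and $\theta=3^{-6m}$. Suppose that $\|\nu\|\le m$ and $\|\phi-\hat\nu\|_\infty\le\theta$. Let $\lambda$ be a probability measure on $G$ such that $\lambda^{j+1}\tilde\lambda^j\phi(0)$ is within $\theta$ of an integer $b_j$ for $0\le j\le J$. Then $b_0=b_1=\dots=b_J$.
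\end{lemma}

{\bf Proof.}
We have $|b_j-\int\hat\lambda|\hat\lambda|^{2j}d\nu|\le2\theta$. So $|b_j|\le m+1$, and every polynomial $q(z)=\sum q_jz^j$ of degree at most $J$ satisfies
\begin{equation}\label{f:poly}
\Big|\sum q_jb_j\Big|\le m\max_{0\le t\le1}|tq(t^2)|+2\theta\sum|q_j|\,.
\end{equation}
Fix an odd $n$ with $4m\le n\le5m$. For $q=z^j(1-z)^n$, $1\le j\le J-n$, the maximum in (\ref{f:poly}) is at most $1/n$. The left side is then an integer smaller than one, so it vanishes. Thus $b_1,\dots,b_J$ are consecutive values of a polynomial of degree less than $n$. Since $J>(2m+3)n$, some value occurs more than $n$ times, and the polynomial is constant.

Now define $q$ by $q(t^2)=\pm T_n(t)/(nt)$ and $q(0)=1$, where $T_n$ is the Chebyshev polynomial. Then $|tq(t^2)|\le1/n$ on $[0,1]$ and $\sum|q_j|\le3^n$. As $\sum q_jb_j=b_0-b_1+q(1)b_1$, we get
$$|b_0-b_1|\le(2m+1)/n+2\theta3^n\le5/8+2/9<1\,.$$
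$\hfill\Box$

\begin{lemma}\label{l:abelian}
Let $g:G\to\Z$, $\|\nu\|\le M$ and $\|g-\hat\nu\|_\infty\le\ve=e^{-L}$, where $L\ge C_3M$. Suppose that
$$s(g)>\exp\left(C_4M(L+M\log L)\right)\,.$$
Then there are a probability measure $P$ with $\hat P\ge0$ and an integer--valued function $g'\not\equiv0$ such that
$$\|Pg-g'\|_\infty\le\frac{\ve}{8M}\,,\qquad\|\hat P\nu\|\le\|\nu\|-\frac18\,.$$
\end{lemma}

{\bf Proof.}
All the inequalities below which require $\ve$ to be small hold once $C_3$ is large.

{\it Step 1: the choice of a measure.}
Let $\Theta$ be the number from Lemma \ref{l:energy} with $m=4M$ and $\delta=4\ve$. Define $\kappa$ by
$$\kappa^{-1}=20(\Theta+L)\ll L+M\log L\,.$$
If $C_4$ is large, there is a finite set $X$, $|X|\ge2e^{4M/\kappa}$, of points in distinct cosets of $H(g)$ at which $g$ takes the same value $a\ne0$.

For $x\in X$ consider the vector $v_x(\gamma)=\gamma(x)$ in $L^2(|\nu|)$, viewed as a real Hilbert space. Then $\|v_x\|^2\le M$. Let $\mu$ be a probability measure on $X$ which maximizes
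\begin{equation}\label{f:functional}
\|v_\mu\|^2-\kappa\sum_x\mu(x)\log\mu(x)\,.
\end{equation}
The function $-t\log t$ has infinite derivative at zero, so $\mu$ is positive on $X$. Differentiation shows that $\kappa\log\mu(x)-2\la v_x,v_\mu\ra$ is constant. Hence $\max\mu\le e^{4M/\kappa}/|X|\le1/2$. The same relation shows that replacing $\mu$ by a probability measure $\mu'$ changes (\ref{f:functional}) by exactly $\|v_{\mu'}-v_\mu\|^2-\kappa D(\mu'\|\mu)$. Therefore
\begin{equation}\label{f:stable}
\|v_{\mu'}-v_\mu\|^2\le\kappa D(\mu'\|\mu)\quad\mbox{for all }\mu'\,.
\end{equation}

Put $P=\mu\tilde\mu$, so that $\hat P=|\hat\mu|^2$. If $b\notin H(g)$, then the second difference of $g$ with step $b$ is not identically zero, because $g$ is bounded. It takes integer values, so $\int|1-\gamma(b)|^2d|\nu|\ge1-4\ve\ge1/2$. Consequently,
$$\|\nu\|-\|\hat P\nu\|=\frac12\sum_{x,y}\mu(x)\mu(y)\int|1-\gamma(x-y)|^2d|\nu|\ge\frac18\,.$$

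{\it Step 2: second differences.}
Let $\mu_1\le\ve^{-2}\mu$ be a probability measure. Let $p=(x,x')$ and $q=(y,y')$ be independent with law $\omega=\mu_1\times\mu$. Fix $c\in G$ and a sign, and put
$$N(p,q)=g(c+x\pm y)-g(c+x'\pm y)-g(c+x\pm y')+g(c+x'\pm y')\,.$$
We claim that
\begin{equation}\label{f:second}
\Pb(N\ne0)<16\ve^2\,.
\end{equation}
The same expression with ${\rm Re}\,\hat\nu$ in place of $g$ differs from $N$ by at most $4\ve$. It equals $\la V_p,W_q\ra$, where $V_p=v_x-v_{x'}$, $W_q=UV_q$, and $U$ is a real--linear isometry. Namely, $U$ is multiplication by a unimodular function, preceded by complex conjugation when the sign is plus.

If $\rho$ is a probability measure on $X\times X$ with marginals $\rho_1,\rho_2$, then (\ref{f:stable}) gives
$$\|V_\rho\|^2\le2\kappa\left(D(\rho_1\|\mu)+D(\rho_2\|\mu)\right)\le2\kappa D(\rho\|\mu\times\mu)\le2\kappa\left(D(\rho\|\omega)+2L\right)\,.$$
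Hence $|\la V_\rho,W_{\rho'}\ra|\le\kappa(D(\rho\|\omega)+D(\rho'\|\omega)+4L)$ for all $\rho,\rho'$. By the choice of $\kappa$ the conclusion of Lemma \ref{l:energy} fails, and (\ref{f:second}) follows.

{\it Step 3: first differences after many convolutions.}
Keep $\mu_1$ as above and put $\Delta=\mu_1-\mu$. By (\ref{f:second}) we have $\|\Delta^2g\|_\infty\le100M\ve^2$. Take $k=\lceil60M\rceil$ in the identity
$$\mu_1^k-\mu^k-k\mu^{k-1}\Delta=\Delta^2\sum_{i=0}^{k-2}(k-1-i)\mu_1^i\mu^{k-2-i}\,.$$
We obtain
$$\|\Delta\mu^{k-1}g\|_\infty\le2(M+1)/k+50kM\ve^2\le1/10\,.$$
Let $J=\lceil80M^2\rceil$ and $h=\tilde\mu^{J+1}\mu^Jg$. Since $J\ge k$, also $\|\Delta h\|_\infty\le1/10$. Here $\mu_1$ can be $\mu$ conditioned on any set of measure at least $\ve^2$. So for every $c$
\begin{equation}\label{f:far}
\mu\{x:|h(c+x)-\mu h(c)|>1/10\}\le2\ve^2\,.
\end{equation}

{\it Step 4: first differences after one convolution.}
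Fix $c$. Let $x,x',y,y_1,y_2,\dots$ be independent with law $\mu$, and put
$$\phi(z)=g(c+x+z)-g(c+x'+z)\,,$$
$$S_j=y_1+\dots+y_j-y_{j+1}-\dots-y_{2j+1}\,.$$
Given $x,x'$, let $b_j$ be a most likely value of $\phi(S_j)$, and let $e_j$ be the conditional probability that $\phi(S_j)\ne b_j$. If $S'_j$ is an independent copy of $S_j$, then $\E e_j\le\Pb(\phi(S_j)\ne\phi(S'_j))$. Replacing the summands of $S_j$ one at a time and using (\ref{f:second}) with $\mu_1=\mu$, we get $\E e_j\le16(2j+1)\ve^2$.

Thus, outside an event of probability at most $16(J+1)^2\ve^{7/4}$, we have $e_j\le\ve^{1/4}$ for all $j\le J$. In that case $\tilde\mu^{j+1}\mu^j\phi(0)$ is within $6M\ve^{1/4}$ of $b_j$. Also $\phi$ is within $2\ve$ of a function of Wiener norm at most $2M$. Lemma \ref{l:sequence} with $m=2M$ and $\lambda=\tilde\mu$ gives $b_0=b_J$.

On the other hand, $\tilde\mu^{J+1}\mu^J\phi(0)=h(c+x)-h(c+x')$. By (\ref{f:far}) this is at most $1/5$ in modulus outside an event of probability at most $4\ve^2$. So $b_0=0$ outside the two exceptional events. As $\E e_0\le16\ve^2$, we conclude that
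\begin{equation}\label{f:first}
\Pb\left(g(c+x-y)\ne g(c+x'-y)\right)\le\ve^{3/2}\,.
\end{equation}
The only property of $\mu$ used in Steps 2--4 is (\ref{f:stable}), and it is unchanged when $\nu$ is reflected. Hence (\ref{f:first}) holds for the function $g(-z)$ as well.

{\it Step 5: rounding.}
Let $i,j\ge1$, and let $S$ be a sum of $i$ terms with law $\mu$ and $j$ terms with law $\tilde\mu$, all independent. By (\ref{f:first}) and its reflection, resampling one term changes $g(c+S)$ with probability at most $\ve^{3/2}$. So $g(c+S)$ takes a single value with probability at least $1-(i+j)\ve^{3/2}$. Therefore $\mu^i\tilde\mu^jg(c)$ is within $3M(i+j)\ve^{3/2}$ of an integer.

In particular, there is an integer--valued $g'$ with
$$\|Pg-g'\|_\infty\le6M\ve^{3/2}\le\ve/(8M)\,.$$
Moreover, $\mu g(0)=a$, so Lemma \ref{l:sequence} applies with $\phi=g$, $\lambda=\mu$ and $m=2M$. It shows that the integer nearest to $\mu Pg(0)$ is $a\ne0$. Hence $g'\not\equiv0$.
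$\hfill\Box$

\section{Proof of Theorem \ref{t:main}}

In both cases we average $f$ until it is supported on few cosets, subtract the result from $f$, and repeat.

\bigskip

{\bf Proof of (\ref{f:general}).}
Write $f(x)=\la\pi(x)v_0,w\ra$ with $\|v_0\|\le M$ and $\|w\|=1$. Call a vector $v$ an $\ve$--model of $g$ if $|g(x)-\la\pi(x)v,w\ra|\le\ve$ for all $x$. In this case $\pi(\mu)v$ is an $\ve$--model of $\mu g$ for every probability measure $\mu$. Put
$$\ve_0=3^{-2M^2-4}\,,\qquad\eta=\frac{\ve_0}{24M^3}\,,\qquad T=(4M/\eta)^{7M^2}=\exp(O(M^4))\,.$$
Starting from $f_0=f$, we construct integer--valued functions $f_i$ with $3^i\ve_0$--models $v_i$ such that $\|v_i\|^2\le M^2-i/2$. Necessarily $i\le2M^2$, so all errors below are less than $1/10$.

Suppose that $f_i\not\equiv0$. Apply Lemma \ref{l:general} to $f_i$, then to the function it produces, and so on for as long as possible. Each application lowers the squared norm of the model by at least $1/8$ and adds at most $3M\eta$ to the error. So there are at most $8M^2$ applications. We arrive at an integer--valued $g\not\equiv0$ with $s(g)\le T$ and with a $2\cdot3^i\ve_0$--model $u=\pi(\mu)v_i$, where $\mu$ is a probability measure.

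Since $g\not\equiv0$, we have $\|u\|\ge9/10$. Further,
$$\sum_y\mu(y)\|\pi(y)v_i-u\|^2=\|v_i\|^2-\|u\|^2\,.$$
So for some $y$ the vector $v_{i+1}=v_i-\pi(y^{-1})u$ satisfies $\|v_{i+1}\|^2\le\|v_i\|^2-1/2$. It is a $3^{i+1}\ve_0$--model of
$$f_{i+1}(x)=f_i(x)-g(xy^{-1})\,.$$

The construction must end with $f_i\equiv0$ for some $i\le2M^2$. A right translate of a left coset of $H$ is a left coset of a conjugate of $H$. Hence (\ref{f:length}) gives $\ell(f)\le4M^3T$.
$\hfill\Box$

\bigskip

{\bf Proof of (\ref{f:abelian}).}
Now call a measure $\nu$ on $\hat G$ an $\ve$--model of $g$ if $\|g-\hat\nu\|_\infty\le\ve$. Put $\ve_0=4^{-2M-1}e^{-C_3M}$. Starting from $f_0=f=\hat\nu_0$, we construct integer--valued $f_i$ with $4^i\ve_0$--models $\nu_i$ such that $\|\nu_i\|\le M-i/2$. Then $i\le2M$, and all the error bounds below lie between $\ve_0$ and $e^{-C_3M}$. So Lemma \ref{l:abelian} is used with $L\ll M$, and it applies whenever $s(g)>T$, where $T=\exp(O(M^2\log M))$.

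Suppose that $f_i\not\equiv0$, and apply the lemma repeatedly. This can be done at most $8M$ times, and each time the error bound is multiplied by $1+1/(8M)$. We arrive at an integer--valued $g\not\equiv0$ with $s(g)\le T$ and with a $3\cdot4^i\ve_0$--model $\hat Q\nu_i$, where $0\le\hat Q\le1$. Again $\|\hat Q\nu_i\|\ge9/10$. Put
$$f_{i+1}=f_i-g\,,\qquad\nu_{i+1}=(1-\hat Q)\nu_i\,.$$
Then $\nu_{i+1}$ is a $4^{i+1}\ve_0$--model of $f_{i+1}$, and
$$\|\nu_{i+1}\|=\|\nu_i\|-\|\hat Q\nu_i\|\le\|\nu_i\|-1/2\,.$$
The construction ends with $f_i\equiv0$ for some $i\le2M$, and (\ref{f:length}) gives $\ell(f)\le4M^2T$.
$\hfill\Box$

\bigskip

{\bf Remark.}
Two things separate (\ref{f:abelian}) from the bound $\exp(O(M))$. The error is multiplied by a constant at each subtraction, which forces $L\gg M$. Also, the Gaussian decomposition in Lemma \ref{l:energy} costs about $M\log M$ in relative entropy. Both losses would have to be reduced to obtain an exponent below $2$ by this method.

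\end{document}
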